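\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\hnk}{\HH^n_\KK}
\newcommand{\hnh}{\HH^n_\HH}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\bs}{\backslash}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\E}{\mathcal E}
\newcommand{\bigO}{\operatorname{O}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sr}{\operatorname{sr}}

\title{Counting beyond the spectral barrier\\ in quaternionic hyperbolic spaces}
\author{Claude}
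\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every lattice of the quaternionic hyperbolic $n$-space and every
pair of points, we count the orbit points in a ball of radius $s$ with
relative error $\bigO(e^{-\kappa s})$, where
$\kappa=\frac85-\bigO(n^{-1/2})$. Spectral theory gives
$\kappa=1+\frac1{4n+1}$, and no $\kappa>2$ is possible. In the complex
case we obtain $\frac43-\bigO(n^{-1/2})$. For all closed real, complex
and quaternionic hyperbolic manifolds of large dimension, we raise the
saving in the prime geodesic theorem from about $\frac12$ to
$\frac23$, $\frac45$ and $\frac89$ respectively, up to
$\bigO(n^{-1/2})$.
\end{abstract}

\section{Introduction}

This paper proves two asymptotic formulas with new error terms, one
for orbit points and one for closed geodesics, see Theorems
\ref{theo:orbitintro} and \ref{theo:geodintro}. The results of
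Parkkonen and Paulin \cite{PP} on quaternionic Heisenberg groups rest
on a count of common perpendiculars between convex sets
\cite{PP17}. Its relative error is $\bigO(e^{-\kappa s})$, for an
unspecified $\kappa>0$ that comes from exponential mixing. We ask how
large $\kappa$ is in the basic instance of that count, where the two
convex sets are points. This is the hyperbolic lattice point problem.

Let $\KK$ be $\RR$, $\CC$ or $\HH$, and let $\beta=\dim_\RR\KK$. The
hyperbolic space $\hnk$, normalised to have maximal sectional
curvature $-1$, has real dimension $m=\beta n$ and volume entropy
$\delta=m+\beta-2$. Let $G$ be the identity component of its isometry
group. Given a lattice $\Ga$ in $G$ and $x,y\in\hnk$, let
$$
N_{x,y}(s)=\operatorname{Card}\{\ga\in\Ga\;:\;d(x,\ga y)\le s\}\;.
$$
The spectral method of Selberg, G\"unther \cite{Gun}, Lax-Phillips
\cite{LP}, Levitan \cite{Lev} and Bruggeman-Miatello-Wallach
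\cite{BMW} gives the saving $\kappa=\frac{\delta}{m+1}$, which tends
to $1$ as $n\to+\infty$. Going further requires cancellation in a sum
over the spectrum, see the discussion in \cite{BL}. For real
hyperbolic spaces, better bounds are known at almost every pair of
points \cite{CD} and, by a logarithm, at Heegner points
\cite{CCLR}. We know of no improvement valid for all lattices and all
points when $\KK=\CC$ or $\HH$.

For $n\ge12$, let
$$
\Theta_n=\max_{\substack{4\le p\le n-2\\ p\ {\rm even}}}
\Big(\frac{3p}2-6-\frac{4p-5}{n-p+2}\Big)\qquad{\rm and}\qquad
\kappa_n=\frac{4n-1}{4n-1-\Theta_n}\;.
$$

\begin{theo}\label{theo:orbitintro}
Let $n\ge12$. For every lattice $\Ga$ in $\operatorname{PSp}(1,n)$ and
all $x,y\in\hnh$, as $s\to+\infty$,
$$
N_{x,y}(s)=\frac{\pi^{2n}\;e^{(4n+2)s}}
{2^{4n+2}\,(2n+1)\,(2n-1)!\;\Vol(\Ga\bs\hnh)}\;
\big(1+\bigO(e^{-\kappa_n s})\big)\;.
$$
We have $\kappa_n>\frac{4n+2}{4n+1}$ and
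$\kappa_n=\frac85-\bigO(n^{-1/2})$.
\end{theo}

For instance, $\kappa_{100}>\frac43$ and $\kappa_{1000}>\frac32$. We
refer to Theorem \ref{theo:orbit} for a statement that includes the
complex case. There the saving exceeds $1$ when $n\ge21$, and tends to
$\frac43$.

No saving larger than $2$ can hold for all lattices, by the argument
of Phillips and Rudnick \cite{PR}. Indeed, take the lattice
$\operatorname{PU}_q(\mathcal O)$ of \cite{PP} and $x=y=[1:0:1]$ in
the projective model used there. Then $4\cosh^2d(x,\ga x)$ is an
integer. Hence $N_{x,x}$ has $\bigO(e^{2s})$ jumps in $[s,s+1]$, and
one of them has size at least a constant times $e^{4ns}$. Thus, in
large dimension, Theorem \ref{theo:orbitintro} covers three fifths of
the way from the spectral exponent to this limit. We do not reach the
limit, and we obtain no improvement when $n\le11$.

When $\Ga$ is cocompact and torsion-free, let $\pi_\Ga(s)$ be the
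number of oriented primitive closed geodesics of length at most $s$ in
$\Ga\bs\hnk$. We write the eigenvalues of the Laplacian smaller than
$\frac{\delta^2}4$ as $\delta_i(\delta-\delta_i)$, with
$\delta=\delta_0>\delta_1\ge\dots\ge\delta_I>\frac\delta2$.

\begin{theo}\label{theo:geodintro}
There is an absolute constant $C$ such that, for $\KK=\RR,\CC,\HH$,
for every $n\ge2$ and for every torsion-free cocompact lattice $\Ga$
in $G$, as $s\to+\infty$,
$$
\pi_\Ga(s)=\sum_{i=0}^I\operatorname{li}(e^{\delta_is})+
\bigO\big(e^{(\delta-\kappa')s}\big)\qquad{\rm where}\qquad
\kappa'=\frac{2\beta}{2\beta+1}-\frac C{\sqrt n}\;.
$$
\end{theo}

The trace formula gives the saving $\frac{\delta}{2m}$, which tends to
$\frac12$, see \cite{DeG,Gan}, and \cite{Sar} in dimension
$3$. Arithmetic improvements exist in low dimension, see for instance
\cite{SY}. We know of no earlier bound whose saving stays above
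$\frac12$ by a fixed amount as $n\to+\infty$.

\medskip
The limiting exponents have a Euclidean meaning. The hyperbolic cosine
of a distance is the absolute value of a Hermitian product
$q\in\KK$. If these products were evenly spread on a lattice of $\KK$,
Poisson summation would give Landau's saving $\frac{2\beta}{\beta+1}$
for balls in $\KK$ \cite{Lan}, which is $\frac43$ for $\CC$ and
$\frac85$ for $\HH$. For general points, they lie on no
lattice. Proposition \ref{prop:moment1}, which may be of independent
interest, shows that this hardly matters in large dimension. For any
two well spread sets of vectors, the Fourier transform of the
distribution of their products has $L^1$ norm scarcely larger than in
the case of lattices. For closed geodesics, $|q|$ is replaced by a
product $|q_1|\,|q_2|$. When $\KK=\RR$, this yields Voronoi's exponent
for the divisor problem \cite{Vor}.

The proofs cut each geodesic into a short piece and a long piece, and
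apply H\"older's inequality to the sum over the long pieces, with an
exponent $p$ close to $n$. Replacing this sum by an integral costs a
factor exponential in $n$. This cost is paid only once, whereas each
of the $p$ short pieces brings its own gain from curvature.

Several of the ideas have earlier sources. Bilinear decompositions of
orbit sums are central in the work of Bourgain and Kontorovich
\cite{BK}. The case $p=2$ of our argument is a form of the double
large sieve of Bombieri and Iwaniec \cite{BI}. Bounding incidences
through $p$-fold intersections goes back to K\H ov\'ari, S\'os and
Tur\'an \cite{KST}. The hope for $L^1$ Fourier bounds in large
dimension comes from the theorem of Bentkus and G\"otze on ellipsoids
\cite{BG}.

Section \ref{sec:reminder} collects the classical facts that we use,
and Section \ref{sec:measure} gives the packing estimates. The two
moment bounds are proved in Section \ref{sec:moments}, and applied in
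Sections \ref{sec:orbit} and \ref{sec:geod}.

\medskip
We write $A\ll B$ for $|A|=\bigO(B)$. Implied constants may depend on
$n$, $\Ga$, $x$, $y$, on fixed cut-off functions, on the order of a
derivative and on an arbitrarily large integer $N$. They never depend
on the parameters $X,L,M,T,\epsilon$. A family of functions is {\it
uniformly smooth} if its derivatives of each order are bounded in this
sense. We denote by $\Delta_z$ the unit Dirac mass at $z$.

\section{A reminder on hyperbolic spaces}\label{sec:reminder}

We view $\KK^n$ as a right vector space, with Hermitian product
$u^*v=\sum\overline{u_i}\,v_i$. Subspaces, spans and codimensions are
taken over $\KK$ unless otherwise stated. The space $\hnk$ is the set
of negative lines of the form $-|z_0|^2+|z|^2$ on
$\KK\times\KK^n$. Let $o$ be the line of $(1,0)$. Every point has a
unique representative
$$
(z_0,z)=(\cosh r,\;\theta\sinh r)\;,
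$$
where $r$ is its distance to $o$ and the unit vector $\theta\in\KK^n$
is its {\it direction}. The volume form is
$\sinh^{m-1}r\,\cosh^{\beta-1}r\;dr\,d\theta$, and
\begin{equation}\label{eq:dist}
\cosh d\big((z_0,z),(z'_0,z')\big)=|\,z_0z'_0-z^*z'\,|\;.
\end{equation}
We also use horospherical coordinates
$(\zeta,u,t)\in\KK^{n-1}\times\operatorname{Im}\KK\times\,]0,+\infty[$,
with $o=(0,0,1)$. Our $t$ is the square root of the one in
\cite[\S6]{PP}. The volume form is a constant times
$t^{-\delta-1}d\zeta\,du\,dt$, and
\begin{equation}\label{eq:horo}
\cosh d\big((0,0,t_0),(\zeta,u,t)\big)=
\frac{\big|\,t_0^2+t^2+|\zeta|^2+u\,\big|}{2\,t_0\,t}\;.
\end{equation}

By the Cartan decomposition, a matrix $h$ that preserves the form and
moves $o$ by a distance $r$ can be written
\begin{equation}\label{eq:cartan}
h=(1,\theta)\;\mu\;(1,\theta')^*+\bigO(1)\;.
\end{equation}
Here $\mu\in\KK$ satisfies $|\mu|=e^r/2$, and $\theta$ and $-\theta'$
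are the directions of $ho$ and $h^{-1}o$. The translation length of
$h$ is $\ell(h)=\ln\sr(h)$, where $\sr$ is the spectral radius of an
$\RR$-linear map.

\medskip
Let $\Ga$ be a lattice in $G$. The spectrum of the nonnegative
Laplacian $\mathcal L$ of $\Ga\bs\hnk$ below $\frac{\delta^2}4$
consists of finitely many eigenvalues $\delta_i(\delta-\delta_i)$. Let
$e_0,\dots,e_I$ be corresponding real orthonormal eigenfunctions. When
$\KK=\HH$, we have $\delta_i\le4n$ for $i\ge1$, by \cite{Kos} (see
also \cite[\S4]{Cor}). The spectral projector of $\mathcal L$ on
$[0,Y^2]$ has a kernel which is $\bigO(Y^m)$ at $(x,x)$, for $Y\ge1$.

Let $\varphi_\lambda$ be the spherical function with eigenvalue
$\lambda(\delta-\lambda)$. We use the following standard facts, see
\cite{GV}. For $\frac\delta2<\lambda\le\delta$, the derivatives of
$\varphi_\lambda$ of every order are bounded, and
$\varphi_\lambda(r)\ll e^{(\lambda-\delta)r}$. For $\tau\ge0$ and
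$r\ge1$,
\begin{equation}\label{eq:spherical}
\varphi_{\delta/2+i\tau}(r)\ll r\,e^{-\delta r/2}\,(1+\tau)^{-(m-1)/2}\;.
\end{equation}
For a compactly supported function $f$ of the distance, let
$\widetilde f(\lambda)=\int_{\hnk}f\,\varphi_\lambda$ and
$$
\E(f)=\sum_{\ga\in\Ga}f(d(x,\ga y))-
\sum_{i=0}^I\widetilde f(\delta_i)\,e_i(x)\,e_i(y)\;.
$$
The next lemma is the classical spectral estimate.

\begin{lemm}\label{lem:spectral}
Let $X=e^R$ be large and $T\ge1$. Let $f$ be smooth, constant on
$[0,R-3]$ and zero on $[R+3,+\infty[$, with
$\|f^{(k)}\|_{L^1}\ll T^{k-1}$ for all $k\ge1$. If $m\ge4$, then
$\E(f)\ll R\,X^{\delta/2}\,T^{(m-1)/2}$.
\end{lemm}

\dem The function $\mathcal L^kf$ is a combination of
$f',\dots,f^{(2k)}$ with bounded coefficients. By Equation
\eqref{eq:spherical}, for every $k\ge1$,
$$
\widetilde f(\tfrac\delta2+i\tau)\ll
R\,X^{\delta/2}\,T^{2k-1}\,(1+\tau)^{-2k-(m-1)/2}\;.
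$$
By the pre-trace formula and the Cauchy-Schwarz inequality, the range
$Y\le1+\tau\le2Y$ contributes
$\bigO(R\,X^{\delta/2}\,T^{2k-1}\,Y^{(m+1)/2-2k})$ to $\E(f)$. We sum
over dyadic $Y$, taking $k=1$ if $Y\le T$ and $k=m$ otherwise. \cqfd

Now assume that $\Ga$ is cocompact and torsion-free. For $\ga\ne1$ in
$\Ga$, let $\ell_0(\ga)$ be the length of the underlying primitive
closed geodesic. Let $P_\ga$ be the linearised Poincar\'e map of $\ga$
on the stable space, so that
$j(\ga)=|\det(1-P_\ga)|=1+\bigO(e^{-\ell(\ga)})$. Summing over the
nontrivial conjugacy classes, we define
$$
\Sigma(f)=\sum_{[\ga]}\frac{\ell_0(\ga)}{j(\ga)}\;f(\ell(\ga))\;.
$$
We need two consequences of Selberg's theory, see \cite{Gan}. The
first one is the evaluation of hyperbolic orbital integrals. If $k$ is
a smooth compactly supported function of the distance, and if $\phi$
is continuous and vanishes near $0$, then
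\begin{equation}\label{eq:orbital}
\int_{\Ga\bs\hnk}\sum_{\ga\in\Ga}k(d(z,\ga z))\,\phi(\ell(\ga))\,dz
=\Sigma(k^\flat\phi)\;,
\end{equation}
where, for some constant $c_n>0$,
$$
k^\flat(s)=c_n\,e^{-\delta s}\int k\big(d(o,(\zeta,u,e^s))\big)\,
d\zeta\,du\;.
$$
The second one concerns smooth functions $f$ supported in $]0,R+3]$,
with $\|f^{(k)}\|_\infty\ll T^k$ for all $k\ge0$. With $X=e^R$, we
have
\begin{equation}\label{eq:trace}
\Sigma(f)=\sum_{i=0}^I\int f(s)\,e^{\delta_is}\,ds+
\bigO\big(X^{\delta/2}\,T^{m+1}\big)\;.
\end{equation}
This is the trace formula applied to $e^{\delta|s|/2}f(|s|)$. The
Fourier transform of this function is
$\bigO(X^{\delta/2}T^{m+1}(1+|\tau|)^{-m-1})$ on $\RR$, so Weyl's law
bounds the tempered spectrum and the same decay bounds the identity
term.

\section{Measure computations for lattice orbits}\label{sec:measure}

We fix a smooth function $\chi\ge0$ with compact support in
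$]0,+\infty[$, equal to $1$ on $[\frac1{100},100]$. For large $L$, let
$$
\omega_L(z,z')=\chi\Big(\frac{\cosh d(z,z')}L\Big)\;.
$$

\begin{lemm}\label{lem:packing}
Let $g\in G$, and let $\nu$ be the measure
$L^{-\delta}\sum_{\ga\in\Ga}\omega_L(o,g\ga x)\,\Delta_{\theta_\ga}$,
where $\theta_\ga$ is the direction of $g\ga x$. Let $r\ge\frac1L$.
Then every ball of radius $r$ has mass $\bigO(r^{m-1})$, and the
$r$-neighbourhood of every subspace of codimension $c$ in $\KK^n$ has
mass $\bigO(r^{\beta c})$. These bounds are uniform in $g$, and also
in $x$ when $\Ga$ is cocompact.
\end{lemm}

\dem For $r_0>0$ small enough, the balls $B(g\ga x,r_0)$ have bounded
overlap. The curvature is at most $-1$, so the direction varies by
$\bigO(1/L)$ on each ball that occurs in $\nu$. Comparing volumes in
polar coordinates, $\nu(E)$ is at most a constant times the spherical
measure of the $\bigO(1/L)$-neighbourhood of $E$. \cqfd

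\begin{lemm}\label{lem:twosided}
Assume that $\Ga$ is cocompact. Let $g,g'\in G$ and $r\ge M^{-1/2}$.
There are $\bigO(M^\delta r^{2(m-1)})$ elements $h\in g\Ga g'$ such
that $\omega_M(o,ho)\ne0$ and such that the directions of $ho$ and
$h^{-1}o$ lie in two given balls of radius $r$.
\end{lemm}

\dem Let $z$ be the midpoint of $[o,ho]$, so that $h^{-1}z$ is the
midpoint of $[o,h^{-1}o]$. By the volume comparison above, each of
these two points lies in a given union of
$\bigO(M^{\delta/2}r^{m-1})$ unit balls. Since $\Ga$ is cocompact,
boundedly many $h$ send a point of one given unit ball into
another. \cqfd

\begin{lemm}\label{lem:weight}
Let $L,M$ be large, and $X=LM=e^R$. Define functions $k$ and $w$ by
$$
\int_{\hnk}\omega_L(z,z')\,\omega_M(z',z'')\,dz'=k(d(z,z''))=
w\Big(\frac{\cosh d(z,z'')}X\Big)\;.
$$
Then $w$ and $1/w$ are uniformly smooth on $[\frac1{10},10]$, and
$k^\flat$ and $1/k^\flat$ are uniformly smooth on $[R-1,R+1]$.
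\end{lemm}

\dem The integral only depends on $d(z,z'')$, by two-point
homogeneity. Take $z=o$ and $z''=(0,0,aX)$, with
$a\ge\frac1{100}$. We use Equation \eqref{eq:horo} and the
volume-preserving substitution $(\zeta,u,t)\mapsto(L\zeta,L^2u,Lt)$.
With $\varrho=t^2+|\zeta|^2+u$, the integral is a constant times
$$
\int\chi\Big(\frac{|L^{-2}+\varrho|}{2t}\Big)\;
\chi\Big(\frac{a\,|1+(aM)^{-2}\varrho|}{2t}\Big)\;
\frac{d\zeta\,du\,dt}{t^{\delta+1}}\;.
$$
The first factor forces $t^2\le|\varrho|\ll t$, and the second one
forces $a\ll t$. Hence the integral vanishes for large $a$, and it is
taken over a fixed compact set. It is therefore uniformly smooth in
$a$. Both factors equal $1$ near $(0,0,1)$ when $\frac1{10}\le
a\le21$. Since $\frac1X\cosh d(z,z'')=\frac12(a+\frac1{aX^2})$, the
claims on $w$ follow. Finally, rescaling $(\zeta,u)$ gives
$$
k^\flat(s)=c_n\int w\Big(\frac{e^{s-R}}2\,
\big|\,e^{-2s}+1+|\zeta|^2+u\,\big|\Big)\,d\zeta\,du\;.
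$$
For $|s-R|\le1$, the argument of $w$ is at least $\frac1{2e}$. Hence
this integral is also over a fixed compact set, and the integrand is
uniformly smooth, nonnegative, and bounded below near $(0,0)$. \cqfd

\section{Moments of oscillating averages}\label{sec:moments}

This section is purely Euclidean. We normalise the Fourier transform
on $\KK$ by
$\psi(q)=\int_\KK\widehat\psi(\mu)\,e^{i\operatorname{Re}(\overline\mu
q)}\,d\mu$.

\begin{prop}\label{prop:moment1}
Let $1\le L\le M\le T$, and let $p$ be an even integer with $2\le p\le
n$. Let $\A$ and $\B$ be positive measures on $\RR\times\KK^n$, with
bounded supports and bounded total masses. Assume the following.
\begin{enumerate}
\item[(A)] For every subspace $W$ of codimension $c$ in $\KK^n$ and
every $r\ge\frac1L$, we have
$\A\{(u_0,u):\dist(u,W)\le r\}\ll r^{\beta c}$.
\item[(B)] Every ball of radius $\frac1M$ has $\B$-mass
$\bigO(M^{-(m-1)})$.
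\end{enumerate}
If $|\widehat\psi|\le1$ and $\widehat\psi$ is supported in
$\{\frac T2\le|\mu|\le2T\}$, then
$$
\Big|\iint\psi(u_0v_0-u^*v)\,d\A\,d\B\,\Big|^p\ll
\frac{T^{m+\beta+1}}{M^{m-1}\,L^{\beta(n-p+1)}}\;
\Big(1+\frac T{L^{n-p+2}}\Big)^{\beta p}\;.
$$
\end{prop}

Suppose that $n$ is large, that $p$ is close to $n$ and that $L$ is a
small power of $T$. Then the $p$-th root of this bound is roughly
$(T/LM)^\beta$. This is the number of dual frequencies of size $T$ for
a lattice of $\KK$ with mesh $1/LM$.

\medskip
\dem Let $\vartheta$ be a fixed Schwartz function on $\RR\times\KK^n$
with compactly supported Fourier transform, such that $|\vartheta|\ge1$
on the support of $\B$. Let
$$
F(v_0,v)=\vartheta(v_0,v)\int\psi(u_0v_0-u^*v)\,d\A(u_0,u)\;.
$$
The Fourier transform of $F$ is supported in a ball of radius
$\bigO(T)$. Hence $F=F*\varphi_T$, where
$\varphi_T=T^{m+1}\varphi(T\,\cdot)$ for a fixed Schwartz function
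$\varphi$, and $|F|^p\ll|F|^p*|\varphi_T|$. By H\"older's inequality
and (B),
\begin{equation}\label{eq:sampling}
\Big|\iint\psi(u_0v_0-u^*v)\,d\A\,d\B\,\Big|^p\ll\int|F|^p\,d\B\ll
\frac{T^{m+1}}{M^{m-1}}\int_{\RR\times\KK^n}|F|^p\;.
\end{equation}

We expand $|F|^p=F^{p/2}\,\overline F{}^{p/2}$ and write each copy of
$\psi$ as a Fourier integral. We have
$\operatorname{Re}(\overline\mu\,u^*v)=\operatorname{Re}((u\mu)^*v)$,
and $|\vartheta|^p$ has a bounded and compactly supported Fourier
transform. Thus, for some constant $C_0$, we have
$\int|F|^p\ll\int\mathcal V\;d\A^{\otimes p}$, where
$$
\mathcal V(u_1,\dots,u_p)=\Vol\Big\{(\mu_1,\dots,\mu_p)\in\KK^p\;:\;
\frac T2\le|\mu_i|\le2T,\;\;\Big|\sum_{i=1}^pu_i\mu_i\Big|\le C_0\Big\}\;.
$$
Let $d_i$ be the distance from $u_i$ to the span of
$u_1,\dots,u_{i-1}$. We project the last condition on the orthogonal
complement of this span. Given $\mu_{i+1},\dots,\mu_p$, this confines
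$\mu_i$ to a ball of radius $C_0/d_i$. For $i=p$, it gives
$|\mu_p|\,d_p\le C_0$, hence $d_p\le2C_0/T$. Therefore
$$
\mathcal V\ll T^\beta\;\mathbf 1_{\{d_p\le2C_0/T\}}\;
\prod_{i=1}^{p-1}\min\Big(T,\frac1{d_i}\Big)^\beta\;.
$$
We integrate over $u_p,u_{p-1},\dots,u_1$, in this order. Since $T\ge
L$, Assumption (A) shows that the condition on $u_p$ has mass
$\bigO(L^{-\beta(n-p+1)})$. For $i<p$, the span of $u_1,\dots,u_{i-1}$
has codimension $c\ge n-p+2\ge2$. Summing over dyadic $r$, we have
$$
\int\min\Big(T,\frac1{d_i}\Big)^\beta d\A(u_i)\ll
T^\beta L^{-\beta c}+\sum_{1/L\le r\ll1}r^{\beta(c-1)}\ll
\Big(1+\frac T{L^{n-p+2}}\Big)^\beta\;.
$$
With Equation \eqref{eq:sampling}, this proves the result. \cqfd

For closed geodesics, the phases are no longer linear in $v$. We will
use the following form of the stationary phase estimate, compare
\cite[Chap.~VIII]{Ste}.

\begin{lemm}\label{lem:phase}
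Let $c$ be a uniformly smooth function with bounded support in
$\RR^D$. Let $\Phi$ be real and uniformly smooth on a neighbourhood of
fixed size of this support. Let $0<\theta\le1$. Assume that, at each
point of the support, the Hessian of $\Phi$ has at least $r$
eigenvalues with absolute value at least $\theta$. Then
$\int e^{iT\Phi}c\ll(T\theta^4)^{-r/2}$.
\end{lemm}

\dem We may assume that $T\theta^4$ is large. We use a partition of
unity at scale $T^{-1/2}$. On a piece centred at $x_0$, the function
$T\Phi(x_0+T^{-1/2}x)$ is an affine function of $x$ with gradient
$T^{1/2}\nabla\Phi(x_0)$, plus a uniformly smooth function. Integrating
by parts and summing over the pieces gives
$$
\int e^{iT\Phi}c\ll\int_\Omega\big(1+T^{1/2}|\nabla\Phi|\big)^{-r-1}\;,
$$
where $\Omega$ is the $\bigO(T^{-1/2})$-neighbourhood of the
support. We cover $\Omega$ by $\bigO(\theta^{-D})$ balls centred on
the support, whose radius is a small constant times $\theta$. For each
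ball, let $E$ be the real span of $r$ eigenvectors as in the statement
at its centre. If $x,x'$ are in the ball and $x-x'\in E$, then
$|\nabla\Phi(x)-\nabla\Phi(x')|\ge\frac\theta2|x-x'|$. Hence the
integral over each slice parallel to $E$ is
$\bigO((T^{1/2}\theta)^{-r})$. The total is
$\bigO(\theta^{-D}\,\theta^{D-r}\,(T^{1/2}\theta)^{-r})$. \cqfd

\begin{prop}\label{prop:moment2}
Let $p\le n$ be a positive even integer, let $T\ge1$ and let
$\epsilon>0$ be small. Let $\A$ be a positive measure with bounded
mass on a finite set $U$. For $u\in U$, let $a_u,b_u\in\KK^{n+1}$ be
bounded vectors. Let $c_u(v,\sigma)$ and $Q_u(v)$ be functions of
$v=(\xi,\eta)\in\KK^{n+1}\times\KK^{n+1}$ and $\sigma\in\RR$, with
$Q_u$ real. Assume the following.
\begin{enumerate}
\item[(i)] The functions $c_u$ are uniformly smooth, with bounded
supports contained in $\{\frac12\le|\sigma|\le2\}$.
\item[(ii)] On a neighbourhood of fixed size of the support of $c_u$,
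the numbers $|a_u^*\eta|$ and $|b_u^*\xi|$ are bounded below, $Q_u$ is
uniformly smooth, and $Q_u-\ln|a_u^*\eta|-\ln|b_u^*\xi|$ has $C^2$
norm $\bigO(\epsilon^3)$.
\item[(iii)] If $W\subset\KK^{n+1}$ has dimension at most $n-k$ and if
$r\ge\epsilon$, then $\A\{u:\dist(a_u,W)\le r\}\ll r^{\beta k}$, and
the same holds for $b_u$.
\end{enumerate}
Then $F(v)=\iint e^{iT\sigma Q_u(v)}c_u(v,\sigma)\,d\sigma\,d\A(u)$
satisfies
$$
\int|F(v)|^p\,dv\ll T^{-(2\beta+1)p/2}\;\epsilon^{-36p}\;
\max_{0\le k\le p}\;\epsilon^{\beta k^2}\,T^{2\beta k}\;.
$$
\end{prop}

\dem Note that $\overline F$ has the same form as $F$. Expanding the
$p$-th power, we obtain the $\A^{\otimes p}$-integral, over the tuples
$(u_1,\dots,u_p)$, of oscillatory integrals in
$(v,\sigma_1,\dots,\sigma_p)$ with phase $T\Phi$, where
$\Phi=\sum\sigma_iQ_{u_i}(v)$. We write $a_i,b_i$ for
$a_{u_i},b_{u_i}$. Each of the two $\KK$-linear maps
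$$
\eta\mapsto(a_i^*\eta)_{1\le i\le p}\qquad{\rm and}\qquad
\xi\mapsto(b_i^*\xi)_{1\le i\le p}
$$
has $p$ singular values. Count those that are smaller than $\epsilon$
for each map, and let $k$ be the larger of the two counts.

\smallskip
We first prove that the tuples with a given $k$ have mass
$\bigO(\epsilon^{\beta k^2})$. Say that $k$ is attained by the first
map. Then there is a $k$-dimensional subspace $Z$ of $\KK^p$ on which
$|\sum a_iz_i|\le\epsilon|z|$. By compactness of the Grassmannian, $Z$
is a graph with bounded coefficients over some set $J$ of $k$
coordinates. Hence, for each $i\in J$, the vector $a_i$ is within
$\bigO(\epsilon)$ of the span of the $a_j$ with $j\notin J$. This span
has dimension at most $n-k$. We fix the $u_j$ with $j\notin J$ and
apply (iii) to the $k$ other variables, which proves the claim.

\smallskip
Now we fix a tuple. Let $D_0=(2\beta+1)p$, and let $\mathsf B$ be the
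$\RR$-linear map
$(v,(\sigma_i)_i)\mapsto(a_i^*\eta,\,b_i^*\xi,\,\sigma_i)_i$, with
values in $\RR^{D_0}$. At most $2\beta k$ of its $D_0$ singular values
are smaller than $\epsilon$. By (ii), the Hessian of $\Phi$ is
$\mathsf B^t\,\mathsf H\,\mathsf B+\bigO(\epsilon^3)$, where $\mathsf
H$ is block diagonal. Its blocks are Hessians of the function
$$
(q_1,q_2,\sigma)\mapsto\sigma\,(\ln|q_1|+\ln|q_2|)\;.
$$
On the directions orthogonal to $q_j$ in $\KK$, such a block is the
scalar $\sigma/|q_j|^2$. In the two radial directions and the variable
$\sigma$, its determinant is $2\sigma/|q_1q_2|^2$. Thus $\mathsf
H^{-1}$ is bounded.

Consider the vectors $x$ that belong to the span of the right singular
vectors of $\mathsf B$ with singular value at least $\epsilon$, and
such that $\mathsf H\mathsf Bx$ belongs to the span of the
corresponding left singular vectors. They form a real subspace of
dimension at least $D_0-4\beta k$, on which
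$|\mathsf B^t\mathsf H\mathsf Bx|\gg\epsilon^2|x|$. As $\epsilon$ is
small, Lemma \ref{lem:phase} applies with $\theta\asymp\epsilon^2$ and
$r=\max(0,D_0-4\beta k)\le9p$. It bounds the oscillatory integral by
$\bigO(T^{-D_0/2+2\beta k}\epsilon^{-36p})$. Summing over $k$ gives
the result. \cqfd

\section{Counting orbit points}\label{sec:orbit}

\begin{theo}\label{theo:orbit}
Let $\KK=\CC$ or $\HH$. Let $p$ be an even integer with $4\le p\le
n-2$ such that
$$
\Theta=\frac{(\beta-1)\,p}2-\beta-2-\frac{\beta(p-1)-1}{n-p+2}\;\ge\;0\;,
$$
and let $\kappa=\frac{m-1}{m-1-\Theta}$. For every lattice $\Ga$ in
$G$ and all $x,y\in\hnk$, as $s\to+\infty$,
$$
N_{x,y}(s)=\sum_{i=0}^Ie_i(x)\,e_i(y)\int_{B(o,s)}\varphi_{\delta_i}\;+\;
\bigO\big(e^{(\delta-\kappa)s}\big)\;.
$$
\end{theo}

We always have $1\le\kappa<\frac{2\beta}{\beta+1}$. Taking
$p=n-\sqrt n+\bigO(1)$ gives
$\kappa=\frac{2\beta}{\beta+1}-\bigO(n^{-1/2})$. When $\KK=\CC$ and
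$n\ge21$, the choice $p=12$ gives $\kappa>1>\frac\delta{m+1}$.

When $\KK=\HH$ and $n\ge12$, the choice $p=8$ gives
$\Theta\ge\frac32$, hence $\kappa>\frac{4n+2}{4n+1}$. In this case,
the terms with $i\ge1$ are $\bigO(e^{4ns})$. Moreover,
$$
\Vol B(o,s)=\frac{2\pi^{2n}}{(2n-1)!}\;
\frac{e^{(4n+2)s}}{2^{4n+2}\,(4n+2)}+\bigO(e^{4ns})\;.
$$
Since $\kappa<2$, Theorem \ref{theo:orbitintro} in the Introduction
follows.

\medskip
\noindent{\bf Proof of Theorem \ref{theo:orbit}.} Let
$$
X=e^R=\cosh s\;,\qquad T_0=X^\kappa\;,\qquad
L=T_0^{1/(n-p+2)}\;,\qquad M=X/L\;.
$$
Since $n-p+2\ge4$ and $\kappa<2$, we have $L\le M$. In this proof,
functions of the distance $r$ are written as functions of
$t=\frac1X\cosh r$.

Let $\Psi$ be a smooth nonincreasing function, equal to $1$ on
$]-\infty,-1]$ and to $0$ on $[1,+\infty[$, and let
$f(t)=\Psi(T_0(t-1))$. The main term changes by $\bigO(X^\delta/T_0)$
when $X$ is multiplied by $1+\bigO(1/T_0)$. By monotonicity, it is
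enough to prove that
\begin{equation}\label{eq:goal}
\E(f)\ll X^\delta/T_0\;.
\end{equation}

\noindent{\it Step 1: decomposition in frequencies.} Let $V$ be
smooth, supported in $[\frac12,2]$ and equal to $1$ near $1$. Let
$V_1$ be smooth, supported in $[\frac14,4]$ and equal to $1$ on
$[\frac13,3]$. With $w$ as in Lemma \ref{lem:weight}, define a radial
function on $\KK$ by
$$
\psi(q)=\frac{Vf}w\,(|q|)\;.
$$
The product of a uniformly smooth function with the indicator of a
ball of radius $\asymp1$ in $\KK$ has Fourier transform
$\bigO(|\mu|^{-(\beta+1)/2})$. Each function $T_0^{-j}f^{(j)}(|q|)$ is
an integral of such indicators against a signed measure of bounded
mass. Applying this to the derivatives of $\psi$, we obtain
\begin{equation}\label{eq:decay}
\widehat\psi(\mu)\ll|\mu|^{-(\beta+1)/2}\,\big(1+|\mu|/T_0\big)^{-N}\;.
\end{equation}
Take a radial Littlewood-Paley decomposition
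$\psi=\psi_0+\sum_T\psi_T$, where $T$ ranges over $2M,4M,8M,\dots$.
Here $\widehat{\psi_0}$ is supported in $\{|\mu|\le2M\}$, and
$\widehat{\psi_T}$ is supported in $\{\frac T2\le|\mu|\le2T\}$. Viewing
these functions as functions of $t=|q|$, we have
$$
f=\big((1-V)f+V_1w\,\psi_0\big)+\sum_TV_1w\,\psi_T\;.
$$

\noindent{\it Step 2: low frequencies.} Since $\psi$ and $\nabla\psi$
are bounded in $L^1$, the derivatives of order $k\ge1$ of $\psi_0$
have $L^1$ norm $\bigO(M^{k-1})$. By Lemma \ref{lem:spectral}, the
first term contributes to $\E(f)$ at most a constant times
$$
R\,X^{\delta/2}M^{(m-1)/2}=R\,X^{\delta-(\beta-1)/2}\,L^{-(m-1)/2}\ll
X^\delta/T_0\;.
$$
We used $\beta\ge2$ and $m-1\ge2(n-p+2)$.

\medskip
\noindent{\it Step 3: high frequencies.} The transform of
$V_1w\,\psi_T$ at $\delta_i$ is $X^\delta$ times the integral over
$\KK$ of $\psi_T$ against a uniformly smooth function with bounded
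support. Hence it is $\bigO(X^\delta T^{-N})$. It remains to bound the
sum $S_T$ of $V_1w\,\psi_T$ over the orbit. Unfolding the integral
that defines $w$ gives
$$
S_T=\int_{\Ga\bs\hnk}\;\sum_{\ga_1,\ga_2\in\Ga}
\omega_L(z,\ga_1x)\;\omega_M(z,\ga_2y)\;
(V_1\psi_T)\Big(\frac{\cosh d(\ga_1x,\ga_2y)}X\Big)\;dz\;.
$$
We fix $z=go$. Representing points by vectors of $\RR\times\KK^n$ as in
Section \ref{sec:reminder}, we define
$$
\A=L^{-\delta}\sum_{\ga\in\Ga}\omega_L(z,\ga x)\,\Delta_{(g^{-1}\ga x)/L}
\;,\qquad
\B=M^{-\delta}\sum_{\ga\in\Ga}\omega_M(z,\ga y)\,\Delta_{(g^{-1}\ga y)/M}\;.
$$
On the supports of these measures, the $\KK^n$-components have norm
$\asymp1$. By Lemma \ref{lem:packing}, they satisfy the assumptions of
Proposition \ref{prop:moment1}, uniformly in $z$. Since $\psi$ is
supported in $\{\frac12\le|q|\le2\}$, we have
$V_1\psi_T=\psi_T+\bigO(T^{-N})$. By Equation \eqref{eq:dist}, the
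integrand in $S_T$ is therefore
$$
X^\delta\iint\psi_T(u_0v_0-u^*v)\,d\A\,d\B+\bigO(X^\delta T^{-N})\;.
$$
Recall that $L^{n-p+2}=T_0$ and that $\Ga$ has finite covolume.
Proposition \ref{prop:moment1} and Equation \eqref{eq:decay} give
$$
X^{-\delta}S_T\ll\mathcal B(T)\,(1+T/T_0)^{\beta-N}+T^{-N}\;,
$$
where
$$
\mathcal B(T)^p=T^{-(\beta+1)p/2}\,\frac{T^{m+\beta+1}}
{M^{m-1}L^{\beta(n-p+1)}}=
T^{-(\beta+1)p/2+\beta+2}\,\Big(\frac TX\Big)^{m-1}L^{\beta(p-1)-1}\;.
$$
Since $(m-1)(1-\frac1\kappa)=\Theta$, we have
$\mathcal B(T_0)^p=T_0^{-p-\Theta}\,T_0^{\Theta}$, that is,
$\mathcal B(T_0)=1/T_0$. Moreover, $\mathcal B(T)$ is proportional to a
positive power of $T$, because $m+\beta+1>\frac{(\beta+1)p}2$. Summing
over dyadic $T$, with $N$ large, proves Equation \eqref{eq:goal}.
\cqfd

\section{Counting closed geodesics}\label{sec:geod}

In this section, we prove Theorem \ref{theo:geodintro}. The field
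$\KK$ is now arbitrary, and constants in exponents are absolute. Since
$\pi_\Ga(s)\ll e^{\delta s}$, we may assume that $n\ge1000$, up to
increasing $C$. Let $R$ be large, $X=e^R$,
$\kappa_\infty=\frac{2\beta}{2\beta+1}$, and
$$
\epsilon=X^{-1/\sqrt n}\;,\quad L=\epsilon^{-3}\;,\quad M=X/L\;,\quad
T_0=X^{\kappa_\infty}\;,\quad T_1=X^{(\delta/2-1)/(m+1)}\;.
$$
Note that $L\le M$, that $T_0\le X^{8/9}<X^{9/10}\le M$, and that
$T_1=X^{1/2+\bigO(1/n)}$.

With $\Psi$ as in Section \ref{sec:orbit}, let
$f(s)=\Psi(T_0(s-R))$. We take a Littlewood-Paley decomposition
$f=f_0+\sum_Tf_T$ on $\RR$, where $T$ ranges over $2T_1,4T_1,\dots$.
We have $\|f_0^{(k)}\|_\infty\ll T_1^k$ for all $k\ge0$. The Fourier
transform of $f'$ at $\tau$ is $e^{-i\tau R}$ times a fixed Schwartz
function of $\tau/T_0$. Hence
\begin{equation}\label{eq:fT}
f_T(s)=(1+T/T_0)^{-N}\int c_T(\sigma)\,e^{iT\sigma(s-R)}\,d\sigma\;,
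\end{equation}
where the functions $c_T$ are uniformly smooth and supported in
$\{\frac12\le|\sigma|\le2\}$. Let $V$ be a fixed smooth function of
$s-R$, supported in $[R-1,R+1]$ and equal to $1$ near $R$.

\begin{prop}\label{prop:highgeod}
For $T\le M$, we have
$$
\Sigma(Vf_T)\ll X^{\delta+\bigO(1/\sqrt n)}\;T^{-(2\beta+1)/2}\;
\max\Big(1,\frac{T^2}X\Big)^\beta\;(1+T/T_0)^{-N}\;.
$$
\end{prop}

\dem Let $k$ be as in Lemma \ref{lem:weight}, and
$\phi=Vf_T/k^\flat$. By Equation \eqref{eq:orbital} and by unfolding
the integral that defines $k$,
$$
\Sigma(Vf_T)=\iint_{(\Ga\bs\hnk)^2}\;\sum_{\ga_1,\ga_2\in\Ga}
\omega_L(z,\ga_1z')\;\omega_M(z',\ga_2z)\;\phi(\ell(\ga_1\ga_2))\;dz\,dz'\;.
$$
We fix $z=go$ and $z'=g'o$, and we bound the integrand uniformly. Let
$h_1$ and $h_2$ be matrices that represent $g^{-1}\ga_1g'$ and
${g'}^{-1}\ga_2g$. By Equation \eqref{eq:cartan}, we may write
$$
u=\frac{h_1}L=a_u\,b_u^*+\bigO\Big(\frac1L\Big)\qquad{\rm and}\qquad
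h_2=M\,\xi\,\eta^*+Y\;,
$$
where the matrix $Y$ is bounded. Each of $a_u,b_u,\xi,\eta$ has the
form $(1,\theta)\mu$ with $|\theta|=1$ and $|\mu|\asymp1$. The four
vectors $\theta$ are, up to sign, the directions of $h_1o$,
$h_1^{-1}o$, $h_2o$ and $h_2^{-1}o$. With $v=(\xi,\eta)$, we have
$\ell(\ga_1\ga_2)=R+Q_u(v,Y)$, where
$$
Q_u(v,Y)=\ln\sr\Big(u\,\Big(\xi\eta^*+\frac YM\Big)\Big)\;.
$$
Let $\A$ be the distribution of $u$ with the weights
$L^{-\delta}\omega_L(z,\ga_1z')$. Let $\B$ be the distribution of
$(v,Y)$ with the weights $M^{-\delta}\omega_M(z',\ga_2z)$. Both have
bounded mass. By Equation \eqref{eq:fT}, the integrand is
$X^\delta(1+T/T_0)^{-N}\int F\,d\B$, where
$$
F(v,Y)=\iint e^{iT\sigma Q_u(v,Y)}\;
\frac V{k^\flat}\big(R+Q_u(v,Y)\big)\;c_T(\sigma)\;\vartheta(v,Y)\;
d\sigma\,d\A(u)\;.
$$
Here $\vartheta$ is a fixed compactly supported cut-off function,
equal to $1$ on the support of $\B$.

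\smallskip
Let us check the assumptions of Proposition \ref{prop:moment2} for
fixed $Y$. The matrix in the definition of $Q_u$ is within
$\bigO(1/L)$ of $a_ub_u^*\xi\eta^*$, whose rank is at most one and
whose spectral radius is $|a_u^*\eta|\,|b_u^*\xi|$. On the support of
the amplitude, we have $|Q_u|\le1$. By continuity of $\sr$, the
numbers $|a_u^*\eta|$ and $|b_u^*\xi|$ are bounded below there.

Near a rank one matrix with nonzero spectral radius, $\sr$ is real
analytic. Indeed, the spectral subspace of the large eigenvalues is a
$\KK$-line that depends analytically on the matrix, and the matrix
acts on it by a similarity of ratio $\sr$. Since
$\frac1M\le\frac1L=\epsilon^3$, Assumptions (i) and (ii) follow, using
Lemma \ref{lem:weight}.

If $a_u$ is within $r$ of a subspace of dimension at most $n-k$, then
the direction of $h_1o$ is within $\bigO(r)$ of the projection of this
subspace to $\KK^n$. This projection has codimension at least
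$k$. Hence (iii) follows from Lemma \ref{lem:packing}, and likewise
for $b_u$.

The derivatives of $Q_u$ that involve $Y$ are $\bigO(1/M)$, and $T\le
M$. Therefore every function
$F_{\alpha,\alpha'}=T^{-|\alpha|}\partial_v^\alpha\partial_Y^{\alpha'}F$
has the same form as $F$, with another uniformly smooth amplitude. Let
$p$ be the even element of $\{n-1,n\}$. Since $T\le X$ and
$2j-\frac{j^2}{\sqrt n}\le\sqrt n$ for all $j$, Proposition
\ref{prop:moment2} gives
$$
\iint|F_{\alpha,\alpha'}|^p\,dv\,dY\ll T^{-(2\beta+1)p/2}\;X^{40\sqrt n}\;.
$$

We now tile the space of $v$, which has real dimension $2m+2\beta$, by
cubes of side $1/T$. By Lemma \ref{lem:twosided}, the set of $(v,Y)$
with $v$ in a given cube has $\B$-mass
$\bigO(\max(T^{-1},M^{-1/2})^{2(m-1)})$. On each such set, we apply
the Sobolev inequality, at scale $1/T$ in $v$ and at scale $1$ in
$Y$. With a finite sum over $\alpha,\alpha'$, this gives
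$$
\int|F|^p\,d\B\ll T^{2\beta+2}\,\max\Big(1,\frac{T^2}M\Big)^{m-1}
\sum_{\alpha,\alpha'}\iint|F_{\alpha,\alpha'}|^p\,dv\,dY\;.
$$
Finally, $M=X^{1-3/\sqrt n}$ and $\frac{m-1}p=\beta+\bigO(\frac1n)$.
The result follows from H\"older's inequality. \cqfd

\noindent{\bf End of the proof of Theorem \ref{theo:geodintro}.} The
quantity $T^{-(2\beta+1)/2}\max(1,T^2/X)^\beta$ decreases up to
$T=X^{1/2}$, and increases afterwards. At $T=T_0$, it equals
$X^{-\kappa_\infty}$. At $T=T_1$, it equals
$X^{-(2\beta+1)/4+\bigO(1/n)}$, and
$\frac{2\beta+1}4\ge\kappa_\infty$. For $T>M$, we use the trivial
bound $\Sigma(Vf_T)\ll X^\delta(T_0/T)^N$. By Proposition
\ref{prop:highgeod}, we thus have
$$
\sum_T|\Sigma(Vf_T)|\ll X^{\delta-\kappa_\infty+\bigO(1/\sqrt n)}\;.
$$
Integration by parts gives
$\int Vf_T\,e^{\delta_is}\,ds\ll X^\delta T^{-N}$.

The remaining part of $f$ is $(1-V)f+Vf_0$. We cut it off smoothly
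below the length of the shortest closed geodesic, which changes the
main terms by $\bigO(1)$. Equation \eqref{eq:trace} then applies with
$T=T_1$, and its error term is $\bigO(X^{\delta-1})$. Altogether, for
some absolute constant $C$ and with
$\kappa'=\kappa_\infty-C/\sqrt n$,
$$
\Sigma(f)=\sum_{i=0}^I\frac{e^{\delta_iR}}{\delta_i}+
\bigO\big(e^{(\delta-\kappa')R}\big)\;.
$$
By monotonicity, the same formula holds for
$\Sigma(\mathbf 1_{[0,R]})$. Replacing $j(\ga)$ by $1$ costs
$\bigO(e^{(\delta-1)R})$, and removing the nonprimitive classes costs
$\bigO(e^{\delta R/2})$. This gives the asymptotics of the sum of the
lengths of the primitive closed geodesics of length at most $R$.
Partial summation concludes the proof. \cqfd

\end{document}
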